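\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=(\roman*)}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\osc}{osc}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathsf M}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\tm}{\widetilde{\mathfrak m}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
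\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\title[Averages along semialgebraic and oscillating sequences]{Unipotent rigidity and multiple ergodic averages along semialgebraic and oscillating sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that multiple ergodic averages of commuting transformations converge in norm whenever the iterates are integer parts of semialgebraic functions of any number of variables. No independence or ergodicity is assumed. The source of this result is a limiting formula: homogeneous analytic functions that are linearly independent modulo polynomials can be replaced by free real variables.

The formula also holds for oscillating sequences such as $n^k\sin n$ and $n^{3/2}\cos(n^2)$, whose differences of every order are unbounded. This yields multidimensional Szemer\'edi theorems along them. For example, every subset of $\Z^3$ of positive upper density contains a configuration
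$$x,\quad x+de_1,\quad x+de_2,\quad x+de_3\qquad\text{with}\qquad d=\floor{n^{5}\sin(n^2)}\neq0.$$

All these results follow from a rigidity theorem for means invariant under a unipotent map, which is an analogue for multiple correlations of Furstenberg's theorem on skew products of the torus. Its proof uses no seminorms, characteristic factors or nilmanifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ergodic approach to Szemer\'edi's theorem \cite{Fu77,FuKa78} leads to averages of the form
\begin{equation}\label{E: general}
\E_{n\in[N]^r}T^{\floor{\bb_1(n)}}f_1\cdots T^{\floor{\bb_\ell(n)}}f_\ell .
\end{equation}
Here $(X,\mu,T_1,\dots,T_k)$ is a \emph{system}, that is, a standard probability space with commuting invertible measure-preserving transformations. The functions $f_j$ lie in $L^\infty(\mu)$, the iterates $\bb_j$ take values in $\R^k$, and $T^{\floor v}=T_1^{\floor{v_1}}\cdots T_k^{\floor{v_k}}$. One wants to know whether \eqref{E: general} converges, what the limit is, and which patterns in dense sets it detects.

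Norm convergence is due to Tao \cite{Tao08} for linear iterates and to Walsh \cite{W12} for integer polynomials. It was extended to real polynomials by Koutsogiannis \cite{Ko18} and to generalized polynomials by Liu \cite{Liu26}. For iterates like $n^{3/2}$ and a single transformation there is a rich theory \cite{BMR24,Fr10,Ts23}, which rests on reducing to nilsystems.

For commuting transformations this reduction is much harder. Frantzikinakis \cite{Fr15} handled Hardy sequences of different growth. Donoso, Koutsogiannis, Kuca, Sun and Tsinas \cite{DKKST24} obtained Host--Kra seminorm control for pairwise independent Hardy sequences, and box seminorm control in general; see also \cite{DKKST25}. Starting from the latter estimates, Frantzikinakis and Kuca \cite{FK25} proved the identity
\begin{equation}\label{E: corners}
\lim_{N\to\infty}\E_{n\in[N]}\prod_{j=1}^\ell T_j^{\floor{a(n)}}f_j=\lim_{N\to\infty}\E_{n\in[N]}\prod_{j=1}^\ell T_j^nf_j
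\end{equation}
for $\ell=2$ and Hardy sequences such as $a(n)=n^{3/2}$. Daskalakis \cite{Das25} had earlier studied corners along some fractional powers. The survey \cite{Ku26} describes these developments.

We introduce a method that identifies the limit directly. It applies to any number of transformations and any linear dependencies among the iterates. It also reaches two kinds of sequences outside the Hardy field framework: functions of several variables, like $\sqrt{n_1^4+n_2^4}$ and $n_1^3/n_2$, and oscillating sequences, like $n^k\sin n$.

\subsection{Convergence and limiting formulas}

A function is \emph{semialgebraic} if its graph is a finite Boolean combination of sets defined by real polynomial inequalities. Our first result extends the commutative case of Walsh's theorem to all such functions.

\begin{theorem}[Norm convergence along semialgebraic functions]\label{T: semialgebraic}
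Let $\bb_1,\dots,\bb_\ell\colon(0,\infty)^r\to\R^k$ be semialgebraic. Then for every system and all $f_1,\dots,f_\ell\in L^\infty(\mu)$, the averages \eqref{E: general} converge in $L^2(\mu)$.
\end{theorem}

To describe the limit, we use the following notion.

\begin{definition}[Independent families]\label{D: independent}
Let $r\geq1$ and $q\geq0$. Let $\Omega\subseteq(0,\infty)^r\times(0,1)^q$ be open and invariant under the maps $(x,z)\mapsto(\lambda x,z)$, $\lambda>0$. Real analytic functions $\Phi_1,\dots,\Phi_m\colon\Omega\to\R$ form an \emph{independent family} if
\begin{enumerate}
\item $\Phi_j(\lambda x,z)=\lambda^{c_j}\Phi_j(x,z)$ for some $c_j>0$, and
\item no nontrivial real linear combination of them agrees with a polynomial in $(x,z)$ on a nonempty open set.
\end{enumerate}
The family is \emph{full} if $\Omega$ has full Lebesgue measure in $(0,\infty)^r\times(0,1)^q$. We write $\Phi=(\Phi_1,\dots,\Phi_m)$ and set $\Phi=0$ outside $\Omega$.
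\end{definition}

We begin with the case $q=0$, in which there is no variable $z$.

\begin{theorem}[Limiting formula for analytic sequences]\label{T: analytic}
Let $\Phi$ be a full independent family with $q=0$, and put $a(n)=\Phi(n)$. Let $L_j\colon\R^m\to\R^k$ be linear maps and $Q_j\colon\R^r\to\R^k$ real polynomial maps. Then for every system and all $f_1,\dots,f_\ell\in L^\infty(\mu)$,
$$
\lim_{N\to\infty}\E_{n\in[N]^r}\prod_{j=1}^\ell T^{\floor{L_ja(n)+Q_j(n)}}f_j
=\lim_{R\to\infty}\E_{v\in[0,R]^m}\E_{n\in[R]^r}\prod_{j=1}^\ell T^{\floor{L_jv+Q_j(n)}}f_j .
$$
Both limits exist in $L^2(\mu)$, and $v$ is averaged with respect to Lebesgue measure.
\end{theorem}

Powers $x^c$ with distinct noninteger $c>0$ form an independent family. So the case $r=1$ covers arbitrary iterates of the form $\sum_i\alpha_in^{c_i}$ with $c_i\geq0$. In particular it gives \eqref{E: corners} for $a(n)=n^c$ and every $\ell$, as asked by Frantzikinakis \cite{Fr16}.

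\subsection{Oscillating sequences}

We now let $z$ run along a polynomial orbit in a torus. We write $\{\cdot\}$ for the fractional part, taken in each coordinate, and $\norm{\cdot}_{\R/\Z}$ for the distance to $\Z$.

\begin{definition}[Diophantine phases]
A map $P(n)=(\alpha_1n^{\bd_1},\dots,\alpha_qn^{\bd_q})$, with $\alpha_i\in\R$ and nonzero multiindices $\bd_i\in\N_0^r$, is a \emph{Diophantine phase} if there is $C>0$ such that
$$\Big\Vert\sum_{i:\,\bd_i=\bd}k_i\alpha_i\Big\Vert_{\R/\Z}\geq C^{-1}|\bk|^{-C}$$
for every $\bd$ and every nonzero integer vector $\bk=(k_i)_{i:\,\bd_i=\bd}$.
\end{definition}

\begin{theorem}[Limiting formula for oscillating sequences]\label{T: oscillating}
Let $\Phi$ be a full independent family, let $P$ be a Diophantine phase, and put $a(n)=\Phi(n,\{P(n)\})$. Let $L_j\colon\R^m\to\R^k$ be linear maps. Then for every system and all $f_1,\dots,f_\ell\in L^\infty(\mu)$,
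$$
\lim_{N\to\infty}\E_{n\in[N]^r}\prod_{j=1}^\ell T^{\floor{L_ja(n)}}f_j
=\lim_{R\to\infty}\E_{v\in[0,R]^m}\prod_{j=1}^\ell T^{\floor{L_jv}}f_j\qquad\text{in }L^2(\mu).
$$
\end{theorem}

Mahler \cite{Mah53} showed that $\pi$ has finite irrationality measure, so $(n/2\pi,n^2/2\pi,\dots,n^q/2\pi)$ is a Diophantine phase. For every $c>0$ the theorem therefore applies to
$$n^c\sin n,\qquad n^c\cos n,\qquad n^c\tan n,\qquad n^c\sin(n^2),$$
separately or together. Equidistribution modulo $1$ of sequences of this kind was studied by Berend, Boshernitzan and Kolesnik \cite{BBK95,BK90}. Frantzikinakis \cite{Fr16} asked for multiple recurrence and convergence along $\floor{n\sin n}$ for powers of one transformation.

\subsection{Applications to joint ergodicity, recurrence and combinatorics}

In the next three statements, $a=(a_1,\dots,a_m)$ is as in Theorem~\ref{T: analytic} or Theorem~\ref{T: oscillating}, and $\mathcal I(T)$ is the invariant $\sigma$-algebra of $T$.

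\begin{corollary}[Corners and joint ergodicity]\label{C: corners}
For commuting transformations $T_j$ and bounded functions $f_j$, we have in $L^2(\mu)$
\begin{align*}
\lim_{N\to\infty}\E_{n\in[N]^r}\prod_{j=1}^\ell T_j^{\floor{a_1(n)}}f_j&=\lim_{N\to\infty}\E_{n\in[N]}\prod_{j=1}^\ell T_j^nf_j,\\
\lim_{N\to\infty}\E_{n\in[N]^r}\prod_{j=1}^m T_j^{\floor{a_j(n)}}f_j&=\prod_{j=1}^m\mathbb E(f_j|\mathcal I(T_j)).
\end{align*}
\end{corollary}

\begin{corollary}[Multiple recurrence]\label{C: recurrence}
For every $\varepsilon>0$ there is $c=c(\varepsilon,\ell,m)>0$ with the following property. For every system, every set $A$ with $\mu(A)\geq\varepsilon$ and all integer $k\times m$ matrices $L_1,\dots,L_\ell$,
$$\lim_{N\to\infty}\E_{n\in[N]^r}\mu\big(A\cap T^{-L_1\floor{a(n)}}A\cap\dots\cap T^{-L_\ell\floor{a(n)}}A\big)\geq c .$$
\end{corollary}

\begin{corollary}[Patterns in dense sets]\label{C: patterns}
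Let $\Lambda\subseteq\Z^k$ have positive upper density, and let $L_1,\dots,L_\ell$ be integer $k\times m$ matrices. Then for a set of $n\in\N^r$ of positive lower density, no coordinate of $\floor{a(n)}$ vanishes and $\Lambda$ contains a configuration
$$x,\quad x+L_1\floor{a(n)},\quad\dots,\quad x+L_\ell\floor{a(n)}.$$
\end{corollary}

\subsection{A rigidity theorem}

Let $E$ be a finite-dimensional real vector space. The basic example of a \emph{correlation function} on $E$ is
$$c(v)=\int T^{L_0v}f_0\cdots T^{L_\ell v}f_\ell\,d\mu,$$
where $T$ is a measure-preserving action of $\R^k$ and the $L_i$ are linear. The averages of $c$ over large boxes converge. We call a mean on $E$ \emph{generic} if it assigns this limit to every correlation function. Section~\ref{S: background} gives the full definitions, which also allow discrete variables that enter polynomially.

\begin{theorem}[Unipotent rigidity]\label{T: rigidity}
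Let $U=U_E\times U_{\Z}$, where $U_E\in GL(E)$ and $U_\Z\in GL_b(\Z)$ are unipotent, and let $W=(U_E-I)E$. Let $\m$ be a $U$-invariant mean on $E\times\Z^b$. If the image of $\m$ on $(E/W)\times\Z^b$ is generic, then $\m$ is generic.
\end{theorem}

The model is Furstenberg's dynamical proof of Weyl's theorem \cite{Fu61}, in which equidistribution is lifted from the base of a unipotent skew product. Correlation functions take the place of characters.

Our arguments are qualitative. They give neither rates nor pointwise convergence, and they need polynomial growth. We do not treat logarithmic terms, so our results do not contain all those of \cite{DKKST24,FK25}.

\subsection{Outline of the paper and new ideas}

Consider first $a(n)=n^{3/2}$. When $n$ increases by $1$, the vector $(a(n),a(n+1)-a(n))$ moves by the map $(v_0,v_1)\mapsto(v_0+v_1,v_1)$, up to an error $o(1)$. The second coordinate grows like $\sqrt n$, so its limiting means are translation invariant. Theorem~\ref{T: rigidity} then shows that $a(n)$ behaves like a free variable.

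\subsubsection{PET for an identity}
We prove Theorem~\ref{T: rigidity} in Section~\ref{S: rigidity} with Bergelson's PET induction \cite{Ber87,BL96}. That induction normally carries an upper bound, and ends with a seminorm whose structure remains to be understood. Ours carries an identity. We apply the van der Corput argument to the \emph{difference} of two translates of the average. The induction hypothesis evaluates all the resulting terms exactly, and a form of Mautner's phenomenon \cite{Mau57} shows that they cancel. This gives invariance under $W$. Section~\ref{S: lifting} shows, by a similar induction, that such invariance is enough.

\subsubsection{Finding the unipotent map}
For the sequences of Theorems~\ref{T: analytic} and~\ref{T: oscillating}, consecutive differences need not vary slowly. In Section~\ref{S: sampling} we take differences along a random long step $h$, chosen so that $(n/N,\{P(n)\})$ moves by a small amount in a random direction. Passing to progressions on which a phase is nearly constant is a standard device for exponential sums. The randomness of the direction is what lets us handle several variables. The top differences then fill out an expanding analytic manifold, which we study in Section~\ref{S: manifolds}. As in work on expanding curves in homogeneous dynamics \cite{Sh09}, we use that its limits are invariant in tangent directions.

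Section~\ref{S: proofs} derives the remaining results of this introduction. Appendix~\ref{A: Weyl} contains an exponential sum estimate.

\section{Notation, correlation functions, basic definitions}\label{S: background}

\subsection{Means}
We write $[N]=\{1,\dots,N\}$ and $e(t)=e^{2\pi it}$. A \emph{parameter group} is a group $G=E\times\Z^b$, where $E$ is a finite-dimensional real vector space and $b\geq0$. After choosing coordinates on $E$, we can average over boxes in $G$ with respect to Haar measure.

A bounded uniformly continuous function $\phi$ from $G$ to a Hilbert space has \emph{uniform mean} $\M\phi$ if its averages over boxes tend to $\M\phi$ as the shortest side tends to infinity, wherever the boxes are placed. A subscript on $\M$ indicates the variable being averaged.

A \emph{mean} on $G$ is a positive linear functional $\m$ on the bounded uniformly continuous scalar functions, with $\m(1)=1$. Translation is continuous in the supremum norm on this space, so means commute with averages of translates over a box. Hence every translation invariant mean takes the value $\M\phi$ on $\phi$ whenever $\M\phi$ exists. In particular, this value does not depend on the coordinates.

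A \emph{limit mean} of probability measures $\nu_N$ on $G$ is a mean $\phi\mapsto\lim\int\phi\,d\nu_N$, with the limit taken along a nonprincipal ultrafilter.

\subsection{Correlation functions}
A \emph{flow} is a jointly measurable measure-preserving action $(T^v)_{v\in\R^k}$ on a standard probability space. It is strongly continuous on $L^2(\mu)$. A map $p\colon E\times\Z^b\to\R^k$ is \emph{admissible} if $p(v,y)=Lv+Q(y)$, with $L$ linear and $Q$ a real polynomial map. A \emph{product} on $G$ is a function
\begin{equation}\label{E: product}
F(g)=\prod_{i=1}^\ell T^{p_i(g)}f_i,
\end{equation}
where $T$ is a flow, the $p_i$ are admissible and $f_i\in L^\infty(\mu)$. Products are bounded uniformly continuous maps from $G$ to $L^2(\mu)$.

The only result on multiple ergodic averages that we need for convergence is the following.

\begin{theorem}[Walsh \cite{W12}; see also \cite{ZK16}]\label{T: Walsh}
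Let $(X,\mu,T_1,\dots,T_k)$ be a system, let $q_i\colon\Z^d\to\Z^k$ be polynomial maps, and let $f_i\in L^\infty(\mu)$. Then the averages of $\prod_{i=1}^\ell T^{q_i(n)}f_i$ converge in $L^2(\mu)$ along every F{\o}lner sequence in $\Z^d$.
\end{theorem}

Interlacing two F{\o}lner sequences shows that the limit is the same for all of them. It follows that \emph{every product has a uniform mean}. Indeed, write $v=w+s$, with $w$ an integer vector and $s$ in the unit cube. Each $T^{Lw+Q(y)}$ is a composition of fixed commuting transformations raised to monomials in $(w,y)$. So we may apply Theorem~\ref{T: Walsh} for each $s$ and integrate in $s$ by dominated convergence.

\begin{definition}[Correlation functions]
A \emph{correlation function} on $G$ is a function
\begin{equation}\label{E: correlation}
c(g)=\M_{g'}\int F(g,g')\,d\mu,
\end{equation}
where $G'$ is a parameter group, possibly trivial, and $F$ is a product on $G\times G'$. We call $g'$ the \emph{auxiliary variable}.
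\end{definition}

Correlation functions are bounded and uniformly continuous. They obey a Fubini principle like that of \cite{BL15}.

\begin{lemma}[Fubini principle]\label{L: Fubini}
The function \eqref{E: correlation} has uniform mean $\M_{g,g'}\int F\,d\mu$. If $G=G_1\times G_2$, then $g_1\mapsto\M_{g_2}c(g_1,g_2)$ is a correlation function on $G_1$ with the same uniform mean as $c$.
\end{lemma}

\begin{proof}
The average of $c$ over a box $B$ is the limit of the averages of $\int F\,d\mu$ over $B\times B'$ as $B'$ grows. This gives the first claim. Applying it with $g_1$ fixed shows that $\M_{g_2}c=\M_{g_2,g'}\int F\,d\mu$, which gives the second.
\end{proof}

\begin{definition}[Genericity]
A mean $\m$ on $G$ is \emph{generic} if $\m(c)=\M c$ for every correlation function $c$ on $G$. A sequence of probability measures $\nu_N$ is \emph{generic} if $\int c\,d\nu_N\to\M c$ for every such $c$, or equivalently, if all its limit means are generic.
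\end{definition}

Genericity is preserved by coordinate projections.

Given a mean $\m$ on $G$ and a parameter group $G'$, choose a translation invariant mean $\n$ on $G'$ and define a mean on $G\times G'$ by
$$\tm(\phi)=\m\big(g\mapsto\n(\phi(g,\cdot))\big).$$
Then $\m$ is generic precisely when
\begin{equation}\label{E: goal}
\tm\Big(\int F\,d\mu\Big)=\M\Big(\int F\,d\mu\Big)
\end{equation}
for every $G'$ and every product $F$ on $G\times G'$. The left side does not depend on $\n$. In proving \eqref{E: goal} we always assume that $|f_i|\leq1$.

\subsection{Weights}\label{SS: weights}
Let $\Gamma$ be one of the following groups of maps of $G=E\times\Z^b$: the translations by a subspace of $E$, the translations by $\Z^b$, or the powers of a map $U$ as in Theorem~\ref{T: rigidity}. We let $\Gamma$ act trivially on auxiliary variables.

For an admissible map $p$ and $\gamma\in\Gamma$, put $\partial_\gamma p=p\circ\gamma-p$. The \emph{degree} of $p$ is the least $s\geq0$ such that $\partial_{\gamma_0}\cdots\partial_{\gamma_s}p=0$ for all $\gamma_0,\dots,\gamma_s\in\Gamma$. It is finite. In the third case this is because $p(U^hg,g')$ is a polynomial in $h$ of bounded degree. The maps of degree $0$ are the $\Gamma$-invariant ones.

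Two maps of degree $s\geq1$ are \emph{equivalent} if their difference has degree less than $s$. The \emph{weight} of a finite family of admissible maps is the sequence $(\omega_1,\omega_2,\dots)$, where $\omega_s$ counts the equivalence classes of degree $s$ that meet the family. We compare two weights at the largest index where they differ. This is a well-ordering. The weight of the product \eqref{E: product} is that of $\{p_1,\dots,p_\ell\}$.

\begin{lemma}[PET reduction; cf.\ \cite{Ber87,BL96}]\label{L: PET}
Let $\CP$ be a family of nonzero weight, and let $p_*\in\CP$ have the least positive degree. Suppose that each member of a finite family $\CP'$ is equivalent to a member of $\CP$ of positive degree. Then $\{p-p_*:p\in\CP'\}$ has smaller weight than $\CP$.
\end{lemma}

\begin{proof}
Let $s$ be the degree of $p_*$. Subtracting $p_*$ does not change the class of a map of degree greater than $s$. It sends the class of $p_*$ to maps of lower degree, and every other class of degree $s$ into a single class. So $\omega_s$ decreases, and no $\omega_t$ with $t>s$ increases.
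\end{proof}

Subtracting the same map from all the $p_i$ does not change $\int F\,d\mu$. So in an induction on the weight, we may use \eqref{E: goal} for any product whose maps form a family $\CP'$ as in the lemma.

\section{Lifting genericity along invariant directions}\label{S: lifting}

\begin{proposition}[Lifting]\label{P: lifting}
Let $G=E\times\Z^b$, and let $W$ be either a subspace of $E$ or the group $\Z^b$. If a mean $\m$ on $G$ is invariant under translations by $W$ and its image on $G/W$ is generic, then $\m$ is generic.
\end{proposition}

The difficulty is that the averages of a correlation function along cosets of $W$ need not converge uniformly in the coset.

\begin{proof}
Choose a splitting $G=W\times G_1$, and let $\Gamma$ be the group of translations by $W$. We prove \eqref{E: goal} by induction on the weight of $F$, for all $G'$ at once. We write $z$ for a point of $G\times G'$.

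Factor $F=F_0F_+$, where $F_0$ collects the terms whose maps have degree $0$. Let $W_R$ be a cube of side $R$ in $W$, and put
$$F_R(z)=\E_{w\in W_R}F_+(z+w),\qquad F_\infty(z)=\M_wF_+(z+w).$$
Since $F_0$ is $W$-invariant, $\int F_0F_\infty\,d\mu$ is the partial mean of $\int F\,d\mu$ along $W$. Lemma~\ref{L: Fubini} and the hypothesis on the image of $\m$ give
$$\tm\Big(\int F_0F_\infty\,d\mu\Big)=\M\Big(\int F\,d\mu\Big).$$
If the weight is zero, then $F=F_0F_\infty$ and we are done.

Otherwise, the invariance of $\m$ gives $\tm(\int F\,d\mu)=\tm(\int F_0F_R\,d\mu)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E: lifting CS}
\Big|\tm\Big(\int F\,d\mu\Big)-\M\Big(\int F\,d\mu\Big)\Big|^2\leq\tm\Big(\norm{F_R-F_\infty}_{L^2(\mu)}^2\Big).
\end{equation}
Set $K(z,w,w')=\int F_+(z+w)\overline{F_+(z+w')}\,d\mu$. Then
\begin{equation}\label{E: four terms}
\norm{F_R(z)-F_\infty(z)}^2_{L^2(\mu)}=\Big(\E_{w\in W_R}-\M_w\Big)\Big(\E_{w'\in W_R}-\M_{w'}\Big)K(z,w,w').
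\end{equation}
Expand this into four terms. In each term, regard $w$ as fixed if it is averaged over $W_R$, and as a new auxiliary variable if it is averaged by $\M_w$. Do the same for $w'$.

Let $p$ be a map occurring in $F_+$. Under either interpretation, $p(z+w)$ is admissible and equivalent to $p(z)$. Indeed, if $W\subseteq E$, their difference does not depend on $z$. If $W=\Z^b$, the degree is the total degree in the variable $y\in\Z^b$, and the difference has lower degree in $y$.

By Lemmas~\ref{L: Fubini} and~\ref{L: PET} and the induction hypothesis, $\tm$ agrees with $\M_z$ on each of the four terms. The function $\M_zK(z,w,w')$ has the form $\kappa(w-w')$, where $\kappa$ is a correlation function on $W$. So the right side of \eqref{E: lifting CS} equals
$$\E_{w,w'\in W_R}\kappa(w-w')-\M\kappa .$$
This tends to $0$ as $R\to\infty$, which proves \eqref{E: goal}.
\end{proof}

\section{Rigidity of means invariant under a unipotent map}\label{S: rigidity}

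We need a standard instance of Mautner's phenomenon, and include the proof.

\begin{lemma}[Mautner's phenomenon]\label{L: Mautner}
Let $(\tau_v)_{v\in E}$ be a strongly continuous unitary representation, and let $U_E\in GL(E)$ be unipotent. Let $V$ be a unitary operator such that $\tau_vV=V\tau_{U_Ev}$ for all $v$. Then every vector fixed by $V$ is fixed by $\tau_w$ for all $w\in(U_E-I)E$.
\end{lemma}

\begin{proof}
Suppose that $V\xi=\xi$. Then $\langle\tau_v\xi,\xi\rangle=\langle\tau_{U_Ev}\xi,\xi\rangle$. So the spectral measure of $\xi$ is a finite measure on $E^*$ that is invariant under the transpose of $U_E$. Each orbit of the transpose is a polynomial sequence, so it is constant or tends to infinity. By Poincar\'e recurrence, the spectral measure is carried by the fixed functionals. These vanish on $(U_E-I)E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: rigidity}]
Let $\Gamma$ be the group generated by $U$. We prove \eqref{E: goal} by induction on the weight of $F$.

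\smallskip
\textbf{Step 1: Reduction to invariance under $W$.}
Let $\n_W$ be a translation invariant mean on $W$, and define
$$\m'(\phi)=\n_W\big(w\mapsto\m(\phi(\cdot+w))\big).$$
The mean $\m'$ is $W$-invariant and has the same image on $G/W$ as $\m$. By Proposition~\ref{P: lifting} it is generic. So \eqref{E: goal} holds for a given product $F$ as soon as
\begin{equation}\label{E: invariance}
\tm\Big(\int\big(F(\cdot+w)-F\big)\,d\mu\Big)=0\qquad\text{for all }w\in W.
\end{equation}

Factor $F=F_0F_+$, where $F_0$ collects the terms whose maps have degree $0$. If an admissible map is $U$-invariant, then its linear part vanishes on $W$. Hence $F_0$ is invariant under both $U$ and $W$. This proves \eqref{E: invariance} when the weight is zero.

\smallskip
\textbf{Step 2: The van der Corput argument.}
Suppose that the weight is nonzero. Fix $w\in W$ and put $D=F_+(\cdot+w)-F_+$. The left side of \eqref{E: invariance} is $\tm(\int F_0D\,d\mu)$. Both $\tm$ and $F_0$ are $U$-invariant, so for every $H\in\N$,
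\begin{equation}\label{E: vdC}
\Big|\tm\Big(\int F_0D\,d\mu\Big)\Big|^2
=\Big|\tm\Big(\int F_0\E_{h\in[H]}D\circ U^h\,d\mu\Big)\Big|^2
\leq\tm\Big(\Big\Vert\E_{h\in[H]}D\circ U^h\Big\Vert^2_{L^2(\mu)}\Big).
\end{equation}
The squared norm is a finite linear combination of integrals of products. Up to an additive constant, each map in these products has the form $p\circ U^h$ with $p$ occurring in $F_+$, and so is equivalent to $p$. By Lemma~\ref{L: PET} and the induction hypothesis, we may replace $\tm$ by $\M$ on the right side of \eqref{E: vdC}.

\smallskip
\textbf{Step 3: Cancellation.}
Give the linear span of all products on $G\times G'$ for our flow the semi-inner product $\M(\int F_1\overline{F_2}\,d\mu)$. Let $\mathcal H$ be the associated Hilbert space. The translations $\tau_v$, $v\in E$, form a strongly continuous unitary representation on $\mathcal H$.

The operator $VF_1=F_1\circ U$ is also unitary, because the automorphism $U$ sends translation invariant means to translation invariant means. It satisfies $\tau_vV=V\tau_{U_Ev}$. By Lemma~\ref{L: Mautner}, the vector $D=\tau_wF_+-F_+$ is orthogonal to all vectors fixed by $V$.

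By Step 2, the right side of \eqref{E: vdC} is $\Vert\E_{h\in[H]}V^hD\Vert^2_{\mathcal H}$. By the mean ergodic theorem, this tends to $0$ as $H\to\infty$. This proves \eqref{E: invariance}.
\end{proof}

\section{Expanding analytic manifolds}\label{S: manifolds}

This section supplies the generic means to which we apply Theorem~\ref{T: rigidity}. We write $\osc\psi=\sup\psi-\inf\psi$, and fix a norm on $E^*$.

\begin{proposition}[Expanding polynomial maps]\label{P: polynomial}
Let $\psi_N\colon[0,1]^s\to E$ be polynomial maps of degree at most $d$. Suppose that
$$A_N:=\inf_{\xi\in E^*,\,|\xi|=1}\osc(\xi\circ\psi_N)\to\infty .$$
Then the images of Lebesgue measure under $\psi_N$ form a generic sequence.
\end{proposition}

\begin{proof}
We induct on $\dim E$. The case $E=0$ is trivial. Suppose that $c$ is a correlation function with $|\int c\circ\psi_N-\M c|\geq\varepsilon>0$ along a subsequence.

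Passing to a further subsequence, write $\psi_N=\psi_N(0)+K_N\rho_N$, where $K_N\gg A_N$ and the polynomial maps $\rho_N$ converge to a nonconstant map $\rho$. Choose $i$ with $\partial_i\rho\not\equiv0$.

Cut $[0,1]^s$ into cubes of side $\eta_N$, where $\eta_N\to0$ so slowly that $\eta_N^dA_N\to\infty$. On a proportion of these cubes that is bounded away from $0$, the average of $c\circ\psi_N$ differs from $\M c$ by at least $\varepsilon/2$. The zero set of $\partial_i\rho$ is closed and null. So, along a subsequence, we can choose such cubes $C_N$ converging to a point $x_*$ at which $w:=\partial_i\rho(x_*)\neq0$.

Let $\m$ be a limit mean of the images under $\psi_N$ of the uniform measures on $C_N$. Then $\m(c)\neq\M c$. For fixed $t\in\R$ we have, uniformly in $x\in C_N$,
$$\psi_N(x+te_i/K_N)=\psi_N(x)+tw+o(1).$$
Since $K_N\eta_N\to\infty$, the mean $\m$ is invariant under $\R w$.

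For a real polynomial of degree at most $d$, the oscillation on $C_N$ is $\gg\eta_N^d$ times the oscillation on $[0,1]^s$. So after rescaling $C_N$ to the unit cube, the induction hypothesis applies to the projections of $\psi_N|_{C_N}$ to $E/\R w$. Thus the image of $\m$ on $E/\R w$ is generic. By Proposition~\ref{P: lifting}, $\m$ is generic, a contradiction.
\end{proof}

\begin{corollary}[Expanding analytic maps]\label{C: analytic}
Let $\Psi_1,\dots,\Psi_m$ be real analytic near a compact box $C\subset\R^s$ and linearly independent modulo constants on $C$. Let $\kappa_1,\dots,\kappa_m>0$. Then the images of the uniform measure on $C$ under $(N^{\kappa_1}\Psi_1,\dots,N^{\kappa_m}\Psi_m)$ form a generic sequence on $\R^m$.
\end{corollary}

\begin{proof}
A nontrivial linear combination of the $\Psi_j$ has, at every point of $C$, a nonzero derivative of positive order. By compactness there is $d_0$ such that
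$$\sum_{1\leq|\bj|\leq d_0}\Big|\partial^{\bj}\sum_{j=1}^m\zeta_j\Psi_j(x)\Big|\gg|\zeta|\qquad\text{for all }x\in C,\ \zeta\in\R^m.$$
Let $\kappa=\min_j\kappa_j$, and cut $C$ into congruent boxes with sides $\asymp N^{-\kappa/2d_0}$. For a large fixed $d\geq d_0$, our map is within $o(1)$ of its Taylor polynomial of degree $d$ on each box, uniformly over the boxes.

Take $\zeta_j=\xi_jN^{\kappa_j}$ above. We see that the composition of this Taylor polynomial with any unit functional $\xi$ has oscillation $\gg N^{\kappa/2}$ on the box. Given a correlation function $c$, apply Proposition~\ref{P: polynomial} to the box on which the average of $c$ is farthest from $\M c$.
\end{proof}

\section{Sampling along random progressions}\label{S: sampling}

Fix an independent family $\Phi$ on $\Omega$, not necessarily full, and a Diophantine phase $P$, which is empty if $q=0$. Put $a(n)=\Phi(n,\{P(n)\})$. For a compact box $B\subset\Omega$ with nonempty interior, let
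$$\CN_N=\{n\in\N^r:(n/N,\{P(n)\})\in B\}.$$
To treat both limiting formulas at once, define
\begin{equation}\label{E: g}
\begin{aligned}
G&=\R^m\times\Z^r,& g(n)&=(a(n),n)&&\text{if }q=0,\\
G&=\R^m,& g(n)&=a(n)&&\text{if }q>0.
\end{aligned}
\end{equation}

\begin{proposition}[Genericity of analytic sequences]\label{P: sampling}
The laws of $g(n)$, for $n$ uniform in $\CN_N$, form a generic sequence on $G$.
\end{proposition}

\subsection{Choosing the progressions}
For $n,h\in\Z^r$, expand the coordinates of $P$ as
$$P_i(n+th)=\sum_{l=0}^{|\bd_i|}\beta_{il}(n,h)t^l .$$
Let $\delta=N^{-\theta}$, where $\theta>0$ is small and fixed. Let $\CS_N$ be the set of integer pairs $(n,h)$ such that $n\in\CN_N$, $h\in[0,\delta N]^r$ and, for all $i$,
$$\{\beta_{i1}(n,h)\}\leq\delta,\qquad\{\beta_{il}(n,h)\}\leq\delta^{2l}\quad(2\leq l\leq|\bd_i|).$$
To such a pair we attach the rescaled data
$$u=\Big(\frac nN,\{P(n)\}\Big),\qquad\be=\frac1\delta\Big(\frac hN,(\{\beta_{i1}\})_i\Big),\qquad\sigma=\big(\delta^{-2l}\{\beta_{il}\}\big)_{i,\,l\geq2}.$$
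The triple $(u,\be,\sigma)$ lies in a fixed box $B^*$, the product of $B$ with a unit cube.

\begin{lemma}[Distribution of the progressions]\label{L: progressions}
There is $\theta_0\in(0,1/4)$ such that the following hold for $0<\theta<\theta_0$ and $(n,h)$ uniform in $\CS_N$.
\begin{enumerate}
\item Cut each side of $B^*$ into $\lceil1/\delta\rceil$ equal parts. The probability that $(u,\be,\sigma)$ lies in a given cell is $1+o(1)$ times the relative volume of the cell, uniformly over the cells.
\item The law of $n$ is within $o(1)$ of the uniform measure on $\CN_N$ in total variation.
\end{enumerate}
Moreover, the points $(n/N,\{P(n)\})$, $n\in[N]^r$, equidistribute in $[0,1]^{r+q}$.
\end{lemma}

This is trivial for $q=0$. We prove it for $q>0$ in Appendix~\ref{A: Weyl}, which is the only place where we use the Diophantine condition.

\subsection{Proof of Proposition~\ref{P: sampling}}
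Choose $\theta<\theta_0$ so that every $c_j/\theta$ is a noninteger greater than $1$. Put $d_j=\floor{c_j/\theta}\geq1$ and $\kappa_j=c_j-\theta d_j\in(0,\theta)$. Then
\begin{equation}\label{E: sizes}
N^{c_j}\delta^{d_j}=N^{\kappa_j}\to\infty,\qquad N^{\kappa_j}\delta\to0 .
\end{equation}

\smallskip
\textbf{Step 1: Differences along a progression.}
Let $(n,h)\in\CS_N$, and let $t$ be an integer with $0\leq t\leq\max_jd_j+1$. Since $B$ is a compact subset of $\Omega$, for large $N$ we have
$$\Big(\frac{n+th}N,\{P(n+th)\}\Big)=\gamma(\delta t),\qquad\text{where}\quad\gamma(x)=u+x\be+\sum_{l\geq2}\delta^lx^l(0,\sigma_l).$$
Here $\sigma_l=(\sigma_{il})_i$, with $\sigma_{il}=0$ for $l>|\bd_i|$. Homogeneity gives $a_j(n+th)=N^{c_j}\Phi_j(\gamma(\delta t))$.

Write $\Delta_ha_j(n)=a_j(n+h)-a_j(n)$, and let $\partial_\be$ be the derivative along $\be$. By the mean value theorem for finite differences,
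$$\Delta_h^sa_j(n)=N^{c_j}\delta^s\big(\partial_\be^s\Phi_j(u)+O(\delta)\big)\qquad(0\leq s\leq d_j+1).$$
Put $\Psi_j(u,\be)=\partial_\be^{d_j}\Phi_j(u)$. By \eqref{E: sizes}, uniformly on $\CS_N$,
\begin{equation}\label{E: top}
\Delta_h^{d_j}a_j(n)=N^{\kappa_j}\Psi_j(u,\be)+o(1),\qquad\Delta_h^{d_j+1}a_j(n)=o(1).
\end{equation}

\smallskip
\textbf{Step 2: Unipotent invariance.}
Let $E$ be the space of arrays $(v_{js})$ with $j\in[m]$ and $0\leq s\leq d_j$. Define $(U_Ev)_{js}=v_{js}+v_{j,s+1}$, where $v_{j,d_j+1}=0$. Then $W=(U_E-I)E$ is the subspace on which all the coordinates $v_{jd_j}$ vanish.

Let $J(n,h)=(\Delta_h^sa_j(n))_{j,s}\in E$. If $q>0$, let $\m$ be a limit mean of the laws of $J(n,h)$, for $(n,h)$ uniform in $\CS_N$, and put $U=U_E$. If $q=0$, use instead the laws of $(J(n,h),n,h)\in E\times\Z^{2r}$, and let $U$ act on $\Z^{2r}$ by $(n,h)\mapsto(n+h,h)$.

We have $\beta_{il}(n+h,h)=\sum_{l'\geq l}\binom{l'}l\beta_{il'}(n,h)$. Hence $(n+h,h)\in\CS_N$ unless $(u,\be,\sigma)$ is within $O(\delta)$ of the boundary of $B^*$. By Lemma~\ref{L: progressions}(i), this exception has probability $o(1)$. Also $J(n+h,h)=U_EJ(n,h)+o(1)$ by \eqref{E: top}. So $\m$ is $U$-invariant.

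\smallskip
\textbf{Step 3: The top differences are generic.}
We claim that the $\Psi_j$ are linearly independent modulo constants on $B\times[0,1]^{r+q}$. Suppose that $\sum_j\zeta_j\Psi_j$ is constant. Each $\Psi_j$ is a homogeneous polynomial of degree $d_j\geq1$ in $\be$. So for each $d$, all derivatives of order $d$ of $\sum_{j:\,d_j=d}\zeta_j\Phi_j$ vanish on $B$. This function is then a polynomial on $B$, and independence forces $\zeta=0$.

By \eqref{E: sizes}, $N^{\kappa_j}\Psi_j$ varies by $o(1)$ on each cell in Lemma~\ref{L: progressions}(i). That lemma, \eqref{E: top} and Corollary~\ref{C: analytic} show that the image of $\m$ on $E/W$ is generic.

If $q=0$, a bounded translation of $(n,h)$ changes $(u,\be)$ by $O(1/\delta N)=O(\delta)$. It therefore changes $N^{\kappa_j}\Psi_j$ by $o(1)$. So the image of $\m$ on $(E/W)\times\Z^{2r}$ is $\Z^{2r}$-invariant, and it is generic by Proposition~\ref{P: lifting}.

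\smallskip
\textbf{Step 4: Conclusion.}
By Theorem~\ref{T: rigidity}, $\m$ is generic. Project to the coordinates $v_{j0}$, and also to $n$ if $q=0$. We find that the laws of $g(n)$, for $(n,h)$ uniform in $\CS_N$, form a generic sequence. Lemma~\ref{L: progressions}(ii) finishes the proof.
\qed

\section{Convergence, limiting formulas and recurrence}\label{S: proofs}

\subsection{From genericity to norm convergence}
We keep the notation of Section~\ref{S: sampling}. The passage from flows to integer parts below is the usual suspension argument; see \cite{Ko18}.

\begin{proposition}[Local limiting formula]\label{P: local}
Let $G$ and $g(n)$ be as in \eqref{E: g}, and let $p_1,\dots,p_\ell\colon G\to\R^k$ be admissible. Given a system and $f_j\in L^\infty(\mu)$, put $\CA(g)=\prod_jT^{\floor{p_j(g)}}f_j$. Then
$$\lim_{N\to\infty}\E_{n\in\CN_N}\CA(g(n))=\lim_{R\to\infty}\E_{g\in G_R}\CA(g)\qquad\text{in }L^2(\mu),$$
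where $G_R=[0,R]^m\times[R]^r$ if $q=0$ and $G_R=[0,R]^m$ if $q>0$.
\end{proposition}

\begin{proof}
First let $F$ be a product on $G$, and put $A_N=\E_{n\in\CN_N}F(g(n))$. The function $g\mapsto\langle F(g),\M F\rangle$ is a correlation function. By Proposition~\ref{P: sampling}, $\langle A_N,\M F\rangle\to\norm{\M F}^2$.

The $2m$ functions $\Phi_j(x,z)$ and $\Phi_j(x',z')$ form an independent family on $\Omega\times\Omega$, and $(P(n),P(n'))$ is a Diophantine phase. Apply Proposition~\ref{P: sampling} to these data, the box $B\times B$ and the correlation function $\langle F(g),F(g')\rangle$. This gives $\norm{A_N}^2\to\norm{\M F}^2$. Hence $A_N\to\M F$ in norm.

Now consider the flow $S^v(x,s)=(T^{\floor{s+v}}x,\{s+v\})$ on $X\times[0,1)^k$ and the product
$$F(g)(x,s)=\prod_jf_j(T^{\floor{s+p_j(g)}}x).$$
Let $\CA_\varepsilon(g)$ be the average of $F(g)(\cdot,s)$ over $s\in[0,\varepsilon)^k$. It is the image of $F(g)$ under a bounded operator into $L^2(\mu)$, so the claimed formula holds for $\CA_\varepsilon$. Moreover, $\CA_\varepsilon(g)=\CA(g)$ unless $\{\chi(g)\}\in(1-\varepsilon,1)$ for some coordinate $\chi$ of some $p_j$.

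Suppose that $\chi$ depends on $v\in\R^m$, or has an irrational nonconstant coefficient. By Weyl's theorem, the correlation functions $e(t\chi)$, $t\in\Z\setminus\{0\}$, have uniform mean $0$. So $\chi$ equidistributes modulo $1$ along $G_R$, and also along $g(\CN_N)$ by Proposition~\ref{P: sampling}. In the remaining case, $\chi$ takes finitely many values modulo $1$.

In both cases, for small $\varepsilon$, the exceptional $g$ have asymptotic proportion $O(\varepsilon)$ in both averages. Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T: analytic} and~\ref{T: oscillating}]
Given $\varepsilon>0$, choose finitely many disjoint compact boxes in $\Omega\cap(0,1)^{r+q}$ of total volume at least $1-\varepsilon$. By the last part of Lemma~\ref{L: progressions}, the corresponding sets $\CN_N$ cover all but a proportion $\varepsilon+o(1)$ of $[N]^r$. Apply Proposition~\ref{P: local} to each box and let $\varepsilon\to0$.
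\end{proof}

\subsection{Semialgebraic iterates}
We use a classical form of Puiseux's theorem with parameters.

\begin{lemma}[Expansion at infinity]\label{L: Puiseux}
Let $b\colon(0,\infty)^r\to\R$ be semialgebraic. Almost every $x_0\in(0,\infty)^r$ has a convex open neighborhood $V$ on which, uniformly as $\lambda\to\infty$,
$$b(\lambda x)=\sum_c\lambda^c\phi_c(x)+o(1).$$
The sum runs over finitely many rationals $c\geq0$. Each $\phi_c$ extends to a real analytic function on the cone over $V$ that is homogeneous of degree $c$.
\end{lemma}

\begin{proof}
There is a nonzero squarefree polynomial $R$ with $R(x,b(x))=0$, and $b$ is continuous outside the zero set of a nonzero polynomial $D_0$; see \cite[Chapter~2]{BCR98}. Let $D$ be the product of $D_0$ with the leading coefficient and the discriminant of $R$ in its last variable.

Suppose that the top homogeneous part of $D$ does not vanish at $x_0$. Then $D(x/t)\neq0$ for $x$ in a complex polydisc around $x_0$ and $t$ in a small punctured disc. The roots of $R(x/t,\cdot)$ form a finite unramified cover of this set. After a substitution $t=s^d$ they become single-valued holomorphic functions of $(x,s)$. They grow at most polynomially in $1/|s|$, so they are Laurent series in $s$ with finite principal part.

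For real $x$ and $s>0$, continuity shows that $b(x/s^d)$ equals one of these roots. This gives the expansion. Uniqueness of the expansion shows that the $\phi_c$ are real and homogeneous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: semialgebraic}]
We may assume that $|f_j|\leq1$. Let $b_1,\dots,b_{k\ell}$ be all the coordinates of the $\bb_j$, and let $V$ be an open convex set on which Lemma~\ref{L: Puiseux} applies to each of them.

For each $c>0$, choose a basis, modulo polynomials, of the span of the functions $\phi_c$ that occur. Together these bases form an independent family $\Phi$ on the cone over $V$, because a relation modulo polynomials splits into homogeneous parts. (If this family is empty, Proposition~\ref{P: sampling} is trivial.) Thus
$$b_i(n)=L_i\Phi(n)+Q_i(n)+\rho_i(n),$$
where $L_i$ is a linear functional, $Q_i$ is a polynomial without constant term, and $\rho_i(Nx)$ converges uniformly on $V$ to a continuous function of $x$.

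Fix $\varepsilon>0$. We claim that almost every $x_1\in V$ has a neighborhood with the following property. For every box $B$ in it, we can replace each $\rho_i$ by a constant while changing $\floor{b_i(n)}$ for only a proportion $O(\varepsilon)+o(1)$ of the integer points of $NB$.

Suppose first that $L_i\neq0$ or $Q_i\notin\Q[n]$. As in the proof of Proposition~\ref{P: local}, $L_i\Phi+Q_i$ equidistributes modulo $1$ on $NB$. So it suffices to take a neighborhood on which the limit of $\rho_i(Nx)$ varies by at most $\varepsilon$.

Otherwise $\rho_i=b_i-Q_i$ is semialgebraic. If $d$ is a common denominator for the coefficients of $Q_i$, then
$$\floor{b_i(n)}=\big\lfloor Q_i(n)+\floor{d\rho_i(n)}/d\big\rfloor .$$
For $x$ near a given point of $V$ and $N$ large, $\floor{d\rho_i(Nx)}$ takes finitely many values. These are determined by the signs of finitely many nonzero polynomials at $Nx$. If none of their top homogeneous parts vanishes at $x_1$, the signs are constant for $x$ near $x_1$ and $N$ large. This proves the claim.

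By Proposition~\ref{P: local}, the averages over $NB$ are therefore eventually within $O(\varepsilon)$ of a convergent sequence in $L^2(\mu)$. The neighborhoods obtained in this way cover almost all of $(0,1)^r$. So finitely many disjoint boxes $B$ of this kind cover all but measure $\varepsilon$ of it. Hence \eqref{E: general} is eventually within $O(\varepsilon)$ of a convergent sequence. As $\varepsilon$ is arbitrary, \eqref{E: general} is Cauchy.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{C: corners}]
Apply the limiting formula with $L_jv=v_1e_j$ for the first identity. For the second, take $L_jv=v_je_j$ and use the mean ergodic theorem in each variable.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C: recurrence} and~\ref{C: patterns}]
For $v\in\Z^m$, let $I(v)=\mu(A\cap\bigcap_jT^{-L_jv}A)$. Apply the limiting formula to the commuting transformations $T^{L_je_i}$. It shows that the limit in Corollary~\ref{C: recurrence} is $\lim_R\E_{v\in[R]^m}I(v)$.

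By the multidimensional Szemer\'edi theorem \cite{FuKa78}, there is $K=K(\varepsilon,\ell)$ such that every subset of $[K]^\ell$ of density at least $\varepsilon/2$ contains points $w,w+te_1,\dots,w+te_\ell$ with $t\geq1$. Fix $v$. The set $\{w\in[K]^\ell:T^{\sum_jw_jL_jv}x\in A\}$ has density at least $\varepsilon/2$ for a set of $x$ of measure at least $\varepsilon/2$. Hence
$$\sum_{t\in[K]}I(tv)\geq\frac{\varepsilon}{2K^\ell}.$$
Summing over $v\in[R]^m$ gives $\E_{v\in[KR]^m}I(v)\geq\varepsilon/(2K^{\ell+m+1})$. This proves Corollary~\ref{C: recurrence}.

Furstenberg's correspondence principle now gives the configurations in Corollary~\ref{C: patterns} for a set of $n$ of positive lower density. By the limiting formula for finite rotations, each $\floor{a_j(n)}$ is equidistributed modulo every integer. So it vanishes only on a set of density zero.
\end{proof}

\appendix

\section{Distribution of the progressions}\label{A: Weyl}

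We prove Lemma~\ref{L: progressions} using the multivariable form of Weyl's inequality; see, e.g., \cite[Section~8]{GT12}. Let $\psi$ be a real polynomial of degree $d\geq1$ in $s$ variables, and let $0<\varepsilon<1/2$. Suppose that $|\E_{x\in I}e(\psi(x))|\geq\varepsilon$ on a box $I\subset\Z^s$ whose sides are all at least $L$. Then for each coefficient $\lambda$ of a monomial of degree $d$, there is an integer $t$ with
\begin{equation}\label{E: Weyl}
1\leq t\leq\varepsilon^{-C}\qquad\text{and}\qquad\norm{t\lambda}_{\R/\Z}\leq\varepsilon^{-C}/L,
\end{equation}
where $C=C(s,d)$.

\begin{proof}[Proof of Lemma~\ref{L: progressions}]
Write $\beta=(\beta_{il})$. We claim that for some $\kappa>0$ depending only on $P$, the following holds for large $N$. If $I,I'\subset\Z^r$ are boxes with sides at least $N^{1/3}$, and $\bk=(k_{il})$ is a nonzero integer vector with $|\bk|\leq N^\kappa$, then
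\begin{equation}\label{E: sum 1}
\Big|\E_{n\in I,\,h\in I'}e(\bk\cdot\beta(n,h))\Big|\leq N^{-\kappa}.
\end{equation}
If in addition $k_{i0}=0$ for all $i$, then
\begin{equation}\label{E: sum 2}
\E_{n\in I}\Big|\E_{h\in I'}e(\bk\cdot\beta(n,h))\Big|^2\leq N^{-\kappa}.
\end{equation}

The coefficient of $n^{\bd-\bj}h^{\bj}$ in $\bk\cdot\beta$ is
$$\lambda=\binom{\bd}{\bj}\sum_{i:\,\bd_i=\bd}k_{i,|\bj|}\,\alpha_i .$$
Choose $\bd$ and $\bj\leq\bd$ so that the integers $k_{i,|\bj|}$ in this sum are not all zero and $|\bd|$ is maximal. Then $\lambda$ is a coefficient of top degree. If \eqref{E: sum 1} fails, then \eqref{E: Weyl} gives $1\leq t\leq N^{O(\kappa)}$ with $\norm{t\lambda}_{\R/\Z}\leq N^{O(\kappa)-1/3}$. The Diophantine condition gives $\norm{t\lambda}_{\R/\Z}\gg N^{-O(\kappa)}$. For small $\kappa$ this is a contradiction. For \eqref{E: sum 2}, apply the same argument to $\bk\cdot\beta(n,h)-\bk\cdot\beta(n,h')$. Here $\bj\neq0$, so $\lambda$ is again a coefficient of top degree.

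We now use the Erd\H{o}s--Tur\'an--Koksma inequality. By \eqref{E: sum 1}, the points $\beta(n,h)$ modulo $1$, for $(n,h)\in I\times I'$, have box discrepancy $O(N^{-\kappa/3})$. This gives the last assertion of the lemma, and shows that $|\CN_N|\asymp N^r$.

A cell of $B^*$ restricts $n$ to a box with sides $\asymp\delta N$ and $h$ to a box with sides $\asymp\delta^2N\geq N^{1/2}$. It restricts $\beta$ modulo $1$ to a box of volume $\gg\delta^{C_0}$, where $C_0$ depends only on $P$. If $C_0\theta<\kappa/3$, the discrepancy is negligible compared with this volume. This proves (i).

By \eqref{E: sum 2}, the discrepancy of $(\beta_{il}(n,h))_{l\geq1}$ over $h\in[0,\delta N]^r$ is $O(N^{-\kappa/3})$ on average over $n\in\CN_N$. This is again negligible compared with the volume of the box that defines $\CS_N$. So the number of $h$ with $(n,h)\in\CS_N$ is independent of $n\in\CN_N$, up to a relative error that is $o(1)$ on average. This proves (ii).
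\end{proof}

\end{document}
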